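\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\ba}{\bar\alpha}

\title{Sharp Gaps for the Markovity Conjecture and Marton's Inner Bound\\
for the Two-Receiver Broadcast Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Computer-assisted examples with very small margins have recently shown that the Markovity Conjecture is false and that Marton's inner bound can be smaller than the capacity region. We determine how large both failures can be. For channels with $m$ inputs, the worst-case loss from imposing the conjectured Markov chain is $\Theta(\log\log m)$, both for the dual functional and for Marton's sum-rate. The worst-case ratio of the sum-capacity to Marton's sum-rate is exactly $4/3$, and the worst-case difference is $\Theta(\log m)$. The last two statements remain true for the $k$-letter extension of Marton's bound, for every fixed $k$, so no extension of fixed order gives the capacity region. All proofs are analytic.
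\end{abstract}

\section{Introduction}

Let $T(y,z|x)$ be a discrete memoryless broadcast channel \cite{cover} carrying one private message to each receiver. Throughout, alphabets are finite, logarithms are natural, and auxiliary variables are conditionally independent of $(Y,Z)$ given $X$. For $\alpha\in[0,1]$, $\ba=1-\alpha$ and $c\in\mathbb R^{\cX}$, the dual functional of Marton's sum-rate is
\begin{equation}
\begin{aligned}
G_\alpha(p;c)&=-\alpha H(Y)-\ba H(Z)+I(U;Y)+I(V;Z)-I(U;V)+\E[c_X],\\
F_\alpha(T;c)&=\sup_{p(u,v,x)}G_\alpha(p;c).
\end{aligned}
\end{equation}
Let $F^\circ_\alpha(T;c)$ be the same supremum over laws with $U-X-V$. The \emph{Markovity Conjecture} of Gohari, Liu and Nair \cite[Conjecture~2]{gln} asserts that $F^\circ_\alpha=F_\alpha$.

Marton's inner bound $\cM(T)$ \cite{marton} consists of the nonnegative pairs satisfying
\begin{equation}\label{eq:marton}
\begin{gathered}
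R_1\le I(U,W;Y),\qquad R_2\le I(V,W;Z),\\
R_1+R_2\le\min\{I(W;Y),I(W;Z)\}+I(U;Y|W)+I(V;Z|W)-I(U;V|W)
\end{gathered}
\end{equation}
for some law $p(u,v,w,x)$. Let $\cM^\circ(T)$ be the part obtained from laws with $I(U;V|W,X)=0$, and let $\cC(T)$ be the capacity region. We write $M^\circ\le M\le C$ for the three sum-rates. The normalized $k$-letter sum-rate $M_k(T)=M(T^{\otimes k})/k$ satisfies $M\le M_k\le C$ and tends to $C$ as $k\to\infty$.

Liu and Huang \cite{lh} disproved the Markovity Conjecture with two ternary-input channels. Their larger certified margin, over deterministic rectangular encoders, is about $3\times10^{-4}$ nats. Huang, Liu and Liu \cite{hll} then proved that $M_2>M$ for some channel, so Marton's bound is sub-optimal. Their starting point is a two-letter gain of about $3\times10^{-6}$ nats at a fixed input law. Both papers use interval arithmetic. They leave open whether these gaps can be large, and whether an extension of some fixed order reaches capacity. Our two theorems answer these questions.

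\begin{theorem}[The Markovity gap]\label{thm:markov}
Let $m\ge3$ and $\psi(m)=\log(1+\log_2m)+4\log2$.
\begin{enumerate}
\item[(a)] For every channel with $|\cX|\le m$ and all $\alpha,c$, we have $F_\alpha-F_\alpha^\circ\le\psi(m)$ and $M-M^\circ\le\psi(m)$.
\item[(b)] There are a strictly positive channel with $|\cX|\le m$ and a vector $c$ such that, for all $\alpha\in(0,1)$,
\[
F_\alpha-F_\alpha^\circ\ge\frac{\min\{\alpha,\ba\}}{224}\log\log m-O(1),
\qquad
M-M^\circ\ge\frac1{448}\log\log m-O(1).
\]
The implied constants are absolute.
\end{enumerate}
\end{theorem}

\begin{theorem}[The gap to capacity]\label{thm:capacity}
\leavevmode
\begin{enumerate}
\item[(a)] If $(R_1,R_2)\in\cC(T)$ is nonzero, then $\cM^\circ(T)$ contains every nonnegative pair $(r_1,r_2)$ with
\begin{equation}\label{eq:pentagon}
r_1\le R_1,\qquad r_2\le R_2,\qquad r_1+r_2\le R_1+R_2-\frac{R_1R_2}{R_1+R_2}.
\end{equation}
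In particular, $\frac34\,\cC(T)\subseteq\cM^\circ(T)$.
\item[(b)] Let $k\ge1$ and $n\ge k+3$ be integers, and let $q_1,q_2$ be prime powers. Put
\[
\rho_i=\log q_i,\quad Q=\max\{q_1,q_2\},\quad
\eta=\frac{k\log Q+2}{n},\quad
\delta=3\log\bigl(2^{k+1}(9+2n\log Q)\bigr),
\]
and assume $\eta\le\min\{\rho_1,\rho_2\}$. There is a channel with $|\cX|\le(q_1q_2)^n$ such that
\[
(\rho_1-\eta,\rho_2-\eta)\in\cC(T)\subseteq[0,\rho_1]\times[0,\rho_2]
\]
and
\[
M_j(T)\le\rho_1+\rho_2-\frac{\rho_1\rho_2}{\rho_1+\rho_2}+\delta\qquad\text{for all }j\le k.
\]
\end{enumerate}
\end{theorem}

Given $R_1,R_2>0$, apply (b) with $q_i=2^{\lceil tR_i/\log2\rceil}$ and $n=\lceil\sqrt t\,\rceil$, and let $t\to\infty$. Then $\eta$ and $\delta$ are $o(t)$. After division by $t$, the capacity region tends to the rectangle $[0,R_1]\times[0,R_2]$, while the $k$-letter Marton region tends to the pentagon \eqref{eq:pentagon}. Thus (a) is optimal for every ratio $R_1:R_2$.

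\begin{corollary}\label{cor}
For every fixed $k\ge1$,
\[
\sup_{T:\,C(T)>0}\frac{C(T)}{M_k(T)}=\frac43,
\qquad
\Bigl(\frac1{64k}-o(1)\Bigr)\log m\le\sup_{T:\,|\cX|\le m}\bigl(C(T)-M_k(T)\bigr)\le\log m .
\]
\end{corollary}

The first statement is the case $R_1=R_2$ above. For the second, take $n=8k$ and let $q_1=q_2=q$ be the largest power of two with $q^{16k}\le m$. Then $C\ge\frac74\log q-\frac12$ and $M_k\le(\frac32+o(1))\log q$. The upper bound follows from $C\le\log|\cX|$.

\section{Bridging Markov Laws and Achievable Rates}

This section gives part (a) of each theorem. The constructions in Section~\ref{sec:examples} can be read independently of it.

Any law can be turned into a mixture of Markov laws at a small cost. This is a short consequence of the strong functional representation lemma of Li and El Gamal \cite{lieg}.

\begin{lemma}[Markovization]\label{lem:markovization}
Let $|\cX|\le m$. Every law $p(u,v,x)$ can be extended by a finite variable $\Omega$, independent of $X$, so that $U$ is a function of $(X,\Omega)$ and
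\[
I(U;Y|\Omega)+I(V;Z|\Omega)-I(U;V|\Omega)\ge I(U;Y)+I(V;Z)-I(U;V)-\psi(m).
\]
\end{lemma}

The proof is in Appendix~\ref{app:markovization}. Each law $p(u,v,x|\omega)$ satisfies $U-X-V$ and has the original input marginal. One of these laws therefore has value at least $G_\alpha(p;c)-\psi(m)$. For the sum-rate, apply the lemma given each value of $W$ and replace $W$ by $(W,\Omega)$. This preserves $I(W;Y)$ and $I(W;Z)$, and proves Theorem~\ref{thm:markov}(a).

To compare Markov laws with capacity, we use the outer bound of Nair and El Gamal \cite{neg}: if $(R_1,R_2)\in\cC(T)$, then some law $p(u_0,v_0,x)$ satisfies
\begin{equation}\label{eq:uv}
\begin{gathered}
R_1\le I(U_0;Y),\qquad R_2\le I(V_0;Z),\\
R_1+R_2\le\min\{I(U_0;Y)+I(X;Z|U_0),\ I(V_0;Z)+I(X;Y|V_0)\}.
\end{gathered}
\end{equation}
We mix the two superposition laws appearing in \eqref{eq:uv}, in the manner of randomized time-division (see \cite{gjnw}).

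\begin{lemma}[Mixed superposition]\label{lem:superposition}
Assume \eqref{eq:uv} and let $\tau\in[0,1]$. There is a law with $I(U;V|W,X)=0$ for which the three right-hand sides in \eqref{eq:marton} are at least $R_1$, $R_2$ and $\min\{R_1+\tau R_2,\ R_2+(1-\tau)R_1\}$, respectively.
\end{lemma}

The proof is in Appendix~\ref{app:superposition}. The choice $\tau=R_2/(R_1+R_2)$ gives \eqref{eq:pentagon}. Since $R_1R_2\le(R_1+R_2)^2/4$, the pentagon contains $\frac34(R_1,R_2)$. This proves Theorem~\ref{thm:capacity}(a).

\section{Counterexamples}\label{sec:examples}

\subsection{Counterexample 1: an unbounded Markovity gap}\label{sec:ex1}

In the good non-Markov law below, $U$ and $V$ hold lines with different slopes, and part of the input records only where these lines meet. A Markov law can keep the slopes apart only if $X$ gives away information about them. We will show that this reveals a state $S$ to a receiver, at a cost of order $\log L$.

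Let $L$ be a large integer and $q=2^{L^5}$. Fix a set $\Gamma\subset\F_q$ of $L^2+1$ slopes. A \emph{point} is an element of $(\F_q^2)^L$. A \emph{flat} is a product of $L$ lines in $\F_q^2$ with slopes in $\Gamma$, and $\cF$ is the set of flats. Put
\[
\rho=L\log q,\qquad \varphi=\log|\cF|=L\log(|\Gamma|q),\qquad\text{so that }\rho<\varphi<2\rho.
\]
There are $e^{2\rho}$ points, and each flat contains $e^\rho$ of them.

The input is
\[
X=(J,J',\Lambda,\Lambda',P_{S+1},\dots,P_L).
\]
Here $J,J'\in\mathbb Z_L$, the \emph{state} $S\in\{0,\dots,L-1\}$ is the residue of $J+J'$, the tuples $\Lambda,\Lambda'$ lie in $\cF^S$, and the $P_j$ are points. For $j\le S$, the channel draws $A_j\in\Lambda_j$ and $B_j\in\Lambda'_j$ uniformly and independently. For $j>S$, it sets $A_j=B_j=P_j$. Write
\[
K=(J,J',P_{S+1},\dots,P_L),\qquad K^-=(J,J',P_{S+2},\dots,P_L).
\]
The channel also draws an independent mode $t\in\{1,2,3,4\}$ with probability $w_t$, and outputs $Y=(t,Y_t)$ and $Z=(t,Z_t)$ as in the following table. Mixtures with a mode revealed to both receivers are also used in \cite{hll}.
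\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{cccccc}
\toprule
$t$&$w_t$&$Y_t$&$Z_t$&$h_t(s)$&$g_t(s)$\\
\midrule
1&$w$&$K^-$&$K^-$&$2\log L+2(L-s-1)\rho$&$0$\\
2&$w$&$(J,A_1,\dots,A_L)$&$(J',B_1,\dots,B_L)$&$\log L+2L\rho$&$\log L$\\
3&$w$&$(K,\Lambda)$&$(K,\Lambda')$&$2\log L+2(L-s)\rho+s\varphi$&$s\varphi$\\
4&$\theta w$&$(J,J',\Lambda)$&$(J,J',\Lambda')$&$2\log L+s\varphi$&$s\varphi$\\
\bottomrule
\end{tabular}
\end{center}
We take $\theta=(2\rho-\varphi)/\varphi\in(0,1)$ and $w=1/(3+\theta)>1/4$. With this choice,
\[
R_*=\sum_tw_t\bigl(h_t(s)+g_t(s)\bigr)
\]
does not depend on $s$. For an input $x$ with state $s$, set $c_x=\sum_tw_t(h_t(s)-\log w_t)$.

Counting the possible outputs shows that $H(Y_t),H(Z_t)\le\E h_t(S)$ for every input law. Hence
\begin{equation}\label{eq:cost}
H(Y),\,H(Z)\le\E[c_X].
\end{equation}
Splitting the objective according to the mode gives
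\begin{equation}\label{eq:split}
\begin{aligned}
G_\alpha(p;c)&=R_*-\sum_tw_t\Delta_t,\\
\Delta_t&=\E g_t(S)-\ba H(Y_t)-\alpha H(Z_t)+H(Y_t|U)+H(Z_t|V)+I(U;V).
\end{aligned}
\end{equation}

\subsubsection*{A non-Markov law}

Let $J,J'$ be independent and uniform. Independently of them, draw $L^2$ independent pairs of lines, each uniform among the pairs with distinct slopes in $\Gamma$. Group the first members into flats $\Phi_1,\dots,\Phi_L$ and the second members into flats $\Phi'_1,\dots,\Phi'_L$. Set
\[
U=(J,\Phi_1,\dots,\Phi_L),\qquad V=(J',\Phi'_1,\dots,\Phi'_L).
\]
For $j\le S$ let $(\Lambda_j,\Lambda'_j)=(\Phi_j,\Phi'_j)$. For $j>S$ let $P_j$ be the unique point of $\Phi_j\cap\Phi'_j$.

Each flat and each intersection point is uniform. Therefore $H(Y_t)=H(Z_t)=\E h_t(S)$, and equality holds in \eqref{eq:cost}. Moreover,
\[
I(U;V)=L^2\log(1+L^{-2})\le1.
\]
Given $U$, each $A_j$ lies in a known flat. So $H(Y_t|U)$ is at most
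\[
\log L+\rho\,\E[L-S-1],\qquad L\rho,\qquad\log L+\rho\,\E[L-S],\qquad\log L
\]
for $t=1,2,3,4$, respectively. The same bounds hold for $H(Z_t|V)$. Substitution in \eqref{eq:split} gives $\Delta_t\le1$ for every $t$. By equality in \eqref{eq:cost}, the value of this law is $I(U;Y)+I(V;Z)-I(U;V)$. Thus
\begin{equation}\label{eq:lower}
F_\alpha(T;c)\ge R_*-1,\qquad M(T)\ge R_*-1.
\end{equation}

\subsubsection*{Upper bound for Markov laws}

The first lemma describes all laws whose value is close to $R_*$. The second shows that a Markov law cannot fit this description too closely.

\begin{lemma}[Deficits]\label{lem:deficits}
Let $0<\alpha<1$. Every law has $G_\alpha(p;c)\le R_*$, and the number $\sigma=4(R_*-G_\alpha(p;c))/\min\{\alpha,\ba\}$ is an upper bound for each of the following quantities:
\begin{gather}
I(U;V|K^-),\label{eq:d1}\\
\log L-H(S|U,Y_2),\qquad\log L-H(S|V,Z_2),\label{eq:d2}\\
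H(\Lambda|U,K),\qquad H(\Lambda'|V,K),\label{eq:d3}\\
\varphi\,\E S-H(\Lambda|K),\qquad\varphi\,\E S-H(\Lambda'|K).\label{eq:d4}
\end{gather}
\end{lemma}

\begin{lemma}[Markov obstruction]\label{lem:obstruction}
Let $L$ exceed a suitable absolute constant. If $U-X-V$ and all the quantities \eqref{eq:d1}--\eqref{eq:d4} are at most $\sigma$, then $\sigma\ge\frac18\log L$.
\end{lemma}

The proofs are in Appendices~\ref{app:deficits} and~\ref{app:obstruction}. Together the lemmas give
\begin{equation}\label{eq:upper}
F^\circ_\alpha(T;c)\le R_*-\frac{\min\{\alpha,\ba\}}{32}\log L.
\end{equation}
Next, bound the minimum in \eqref{eq:marton} by the average of its two terms and use \eqref{eq:cost}. The sum-rate of any law is then at most the average over $W$ of $G_{1/2}(p(\cdot|W);c)$. Hence
\[
M^\circ(T)\le F^\circ_{1/2}(T;c)\le R_*-\tfrac1{64}\log L.
\]

Since $|\cX|\le L^2|\cF|^{2L}=\exp(O(L^7))$, we can choose $L$ with $|\cX|\le m$ and $\log L\ge\frac17\log\log m-O(1)$. Comparison with \eqref{eq:lower} gives both estimates in Theorem~\ref{thm:markov}(b). Bounded values of $m$ are covered by the $O(1)$ terms.

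Finally, mix $T$ with a small multiple of the channel whose output pair is uniform. Entropy is uniformly continuous on the output simplices, so the change in each information term is small uniformly over all auxiliary laws. The channel can therefore be taken strictly positive. This completes the proof of Theorem~\ref{thm:markov}.

\subsection{Counterexample 2: the factor $4/3$}\label{sec:ex2}

Here the input is an edge $(A,B)$ of a bipartite graph, and each receiver gets a random hash of one endpoint. If the input is repeated $n$ times, both receivers learn their endpoints, and the penalty $I(A;B)$ is paid only once. A one-letter scheme must pay it at every use or remove it by conditioning on $W$. We choose the graph so that conditioning can make the dependence small only by nearly fixing an endpoint.

Mutual information that cannot be extracted as a common variable goes back to G\'acs and K\"orner \cite{gk}; see \cite{cmrsv} for examples from bipartite graphs. The property we need is the following.

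\begin{lemma}[Locally sparse graph]\label{lem:graph}
Let $N\ge1$, and let $\cA,\cB$ be sets of size at most $\nu$ with $|\cA||\cB|\ge16N$. There is a set $E\subseteq\cA\times\cB$ with $|E|\ge|\cA||\cB|/(2N)$ such that all probability vectors $p$ on $\cA$ and $r$ on $\cB$ satisfy
\[
\sum_{(a,b)\in E}\min\{p(a),\,r(b),\,Np(a)r(b)\}\le D:=2+2\log(4\nu).
\]
\end{lemma}

The proof is in Appendix~\ref{app:graph}. With the parameters of Theorem~\ref{thm:capacity}(b), apply the lemma to
\[
\cA=\F_{q_1}^n,\qquad\cB=\F_{q_2}^n,\qquad N=Q^k,\qquad\nu=Q^n.
\]
The channel has input $X=(A,B)\in E$ and outputs
\begin{equation}
Y=(\xi,\ \xi\cdot A),\qquad Z=(\xi',\ \xi'\cdot B),
\end{equation}
where the channel draws $\xi\in\cA$ and $\xi'\in\cB$ uniformly and independently at each use. As $I(X;Y)\le\rho_1$ and $I(X;Z)\le\rho_2$, we have $\cC(T)\subseteq[0,\rho_1]\times[0,\rho_2]$.

\subsubsection*{Achievability by repetition}

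Let $(A,B)$ be uniform on $E$ and send it $n$ times. A uniform vector in $\F_{q_1}^n$ lies in the span of $i$ given vectors with probability at most $q_1^{i-n}$. The expected nullity of the first receiver's linear system is thus at most $\sum_{i=0}^{n-1}q_1^{i-n}\le1/(q_1-1)$. This gives $H(A|Y^n)\le1$, and likewise $H(B|Z^n)\le1$. Also
\[
H(A|B)\ge\log|E|-n\rho_2\ge n\rho_1-k\log Q-\log2,
\]
and symmetrically for $H(B|A)$. Applying \eqref{eq:marton} to $T^{\otimes n}$ with $U=A$, $V=B$ and constant $W$ shows that $(H(A|B)-1,\,H(B|A)-1)$ is achievable per $n$ uses. Hence $(\rho_1-\eta,\rho_2-\eta)\in\cC(T)$.

\subsubsection*{Upper bound for the $j$-letter Marton region}

Fix $j\le k$, and let $X_i=(A_i,B_i)$, $i\in[j]$, be the inputs. Write $\boldsymbol\xi=(\xi_i)_{i\le j}$ and $\hat Y=(\xi_i\cdot A_i)_{i\le j}$, and define $\boldsymbol\xi'$ and $\hat Z$ in the same way. We use the information densities
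\[
\imath(A)=-\log p(A),\qquad\imath(A|U)=-\log p(A|U),\qquad\imath(U;V)=\log\frac{p(U,V)}{p(U)p(V)}.
\]
For a law of $(U,V,X^j)$, define the random variables
\[
f_U=\min_{S\subseteq[j]}\bigl[\imath(A_S|U)+(j-|S|)\rho_1\bigr],\qquad
f'_V=\min_{S\subseteq[j]}\bigl[\imath(B_S|V)+(j-|S|)\rho_2\bigr].
\]
Let $f$ and $f'$ be the same expressions without conditioning. The next lemma is a form of the usual collision estimate for universal hashing \cite{cw,ill}.

\begin{lemma}[Entropy of the hashes]\label{lem:hash}
We have $|H(\hat Y|\boldsymbol\xi,U)-\E f_U|\le j\log2$. The analogous bounds hold for $f$, $f'$ and $f'_V$.
\end{lemma}

The proof is in Appendix~\ref{app:hash}. Now set
\[
\alpha=\frac{\rho_1}{\rho_1+\rho_2},\qquad
\kappa=\ba\rho_1=\alpha\rho_2=\frac{\rho_1\rho_2}{\rho_1+\rho_2}.
\]
The graph enters the converse through the following inequality.

\begin{lemma}[Pointwise loss]\label{lem:pointwise}
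For every law of $(U,V,X^j)$ there is a random variable $\zeta\ge0$ with $\E\zeta\le\log(2^j(4+D))$ such that, almost surely,
\[
\ba(j\rho_1-f)+\alpha(j\rho_2-f')+f_U+f'_V+\imath(U;V)\ge j\kappa-(j+2)\zeta.
\]
\end{lemma}

The proof is in Appendix~\ref{app:pointwise}. Take expectations and apply Lemma~\ref{lem:hash}. Since $4+D\le9+2n\log Q$, every law satisfies
\begin{equation}\label{eq:loss}
\begin{aligned}
\Xi:={}&\ba\bigl(j\rho_1-H(\hat Y|\boldsymbol\xi)\bigr)+\alpha\bigl(j\rho_2-H(\hat Z|\boldsymbol\xi')\bigr)
+H(\hat Y|\boldsymbol\xi,U)+H(\hat Z|\boldsymbol\xi',V)+I(U;V)\\
\ge{}&j\kappa-(j+2)\E\zeta-3j\log2\ \ge\ j(\kappa-\delta).
\end{aligned}
\end{equation}
For a law that includes $W$, we have
\[
I(W;Y^j)\le j\rho_1-H(\hat Y|\boldsymbol\xi,W),\qquad
I(U;Y^j|W)=H(\hat Y|\boldsymbol\xi,W)-H(\hat Y|\boldsymbol\xi,U,W),
\]
and similarly for the second receiver. Bound the minimum in \eqref{eq:marton} by $\alpha I(W;Y^j)+\ba I(W;Z^j)$. The sum-rate for $T^{\otimes j}$ is then at most $j(\rho_1+\rho_2)$ minus the average of $\Xi$ over the conditional laws given $W$. By \eqref{eq:loss},
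\[
M_j(T)\le\rho_1+\rho_2-\kappa+\delta.
\]
This completes the proof of Theorem~\ref{thm:capacity}.

\section{Concluding Remarks}

The two failures found in \cite{lh,hll} occur on different scales. Imposing the Markov chain can cost arbitrarily many nats, but never more than $\log\log|\cX|+O(1)$. Restricting Marton's bound to a fixed number of letters can cost a fraction of the sum-capacity arbitrarily close to one quarter, and never more. On the second family of channels, Marton's sum-rate is asymptotically no better than mixed superposition coding, while repetition followed by binning nearly gives both receivers their single-user capacities.

We have not determined the best constants in front of $\log\log m$ and $\log m$. Both constructions use large alphabets, so they do not decide whether Marton's bound is optimal for binary inputs.

\appendix

\section{Proof of Lemma \ref{lem:markovization}}\label{app:markovization}

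\begin{proof}
By \cite[Theorem~1]{lieg}, for a finite pair $(X,U)$ there is a finite $\Omega$, independent of $X$, such that $U$ is a function of $(X,\Omega)$ and $I(X;\Omega|U)\le\log_2(I(X;U)+1)+4$, with information measured in bits. In nats, this gives $I(X;\Omega|U)\le\psi(m)$.

Adjoin $V$ so that $\Omega-(U,X)-V$. Since $\Omega$ is independent of $(Y,Z)$, we have $I(U;Y|\Omega)\ge I(U;Y)$ and $I(V;Z|\Omega)\ge I(V;Z)$. Finally,
\[
I(U;V|\Omega)\le I(U;V)+I(\Omega;V|U)\le I(U;V)+I(\Omega;X|U).\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{lem:superposition}}\label{app:superposition}

\begin{proof}
Toss a coin independent of $(U_0,V_0,X)$. With probability $\tau$, let $W=(1,U_0)$, $V=X$ and $U$ be constant. Otherwise let $W=(2,V_0)$, $U=X$ and $V$ be constant. Then $I(U;V|W)=I(U;V|W,X)=0$. By \eqref{eq:uv} and $I(X;Y)\ge I(U_0;Y)$,
\begin{align*}
I(U,W;Y)&=\tau I(U_0;Y)+(1-\tau)I(X;Y)\ge R_1,\\
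I(U,W;Y)+I(V;Z|W)&=\tau\bigl[I(U_0;Y)+I(X;Z|U_0)\bigr]+(1-\tau)I(X;Y)\ge R_1+\tau R_2.
\end{align*}
Symmetrically, $I(V,W;Z)\ge R_2$ and $I(V,W;Z)+I(U;Y|W)\ge R_2+(1-\tau)R_1$.
\end{proof}

\section{Proof of Lemma \ref{lem:deficits}}\label{app:deficits}

\begin{proof}
In mode 1 the outputs coincide, and expanding the entropies gives
\[
\Delta_1=I(U;V|K^-)+H(K^-|U,V).
\]
For the other modes, use $I(V;Z_t)-I(U;V)\le I(V;Z_t|U)\le I(X;Z_t|U)$ and its symmetric version. They give
\[
\Delta_t\ge\alpha\bigl(\E g_t(S)-e_t\bigr)+\ba\bigl(\E g_t(S)-e'_t\bigr),
\]
where $e_t=I(X;Z_t|U)-H(Y_t|U)$ and $e'_t=I(X;Y_t|V)-H(Z_t|V)$.

For mode 2, write
\[
e_2=H(Z_2|U,Y_2)-H(Y_2|U,Z_2)-H(Z_2|X).
\]
The pair $(Y_2,S)$ determines $J'$ and all $B_j$ with $j>S$. So the first entropy is at most $H(S|U,Y_2)+2\rho\,\E S$. The second is at least $H(Y_2|U,Z_2,X)=\rho\,\E S$, and the third equals $\rho\,\E S$. Thus $e_2\le H(S|U,Y_2)$, and likewise $e'_2\le H(S|V,Z_2)$.

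For mode 3, we have $e_3=H(\Lambda'|U,K)-H(\Lambda|U,K)$. Hence
\[
\E g_3(S)-e_3\ge\bigl[\varphi\,\E S-H(\Lambda'|K)\bigr]+H(\Lambda|U,K),
\]
and symmetrically for $e'_3$. The same computation with $(J,J')$ in place of $K$ gives $\Delta_4\ge0$.

All the quantities \eqref{eq:d1}--\eqref{eq:d4} are nonnegative, so every $\Delta_t$ is nonnegative. By \eqref{eq:split} and $w>1/4$, each of $\Delta_1,\Delta_2,\Delta_3$ is at most $4(R_*-G_\alpha)=\sigma\min\{\alpha,\ba\}$. The stated bounds follow.
\end{proof}

\section{Proof of Lemma \ref{lem:obstruction}}\label{app:obstruction}

\begin{proof}
Put $\epsilon=(\sigma+\log2)/\log L$. We may assume $\epsilon\le1$. Let $\mathbb P$ be the given law. For any other law $\mathbb Q$ and any event $\cE$, data processing for relative entropy gives
\begin{equation}\label{eq:change}
\mathbb P(\cE)\le\frac{D(\mathbb P\Vert\mathbb Q)+\log2}{\log(1/\mathbb Q(\cE))}.
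\end{equation}

\emph{Step 1: lists.}
Fix $j\in[L]$, a value $u$ of $U$, and a tuple $z=(a,p_{j+1},\dots,p_L)$ consisting of a label $a\in\mathbb Z_L$ and points. Let $\cL_j(u,z)\subseteq\cF^j$ consist of the length-$j$ prefixes of all $\lambda\in\cF^s$, with $j\le s\le L-1$, for which
\[
\mathbb P\bigl(\Lambda=\lambda\mid U=u,\ K=(a,s-a,p_{s+1},\dots,p_L)\bigr)\ge1/L.
\]
Then $|\cL_j(u,z)|\le L^2$, and $\cL_L$ is empty. Call $\lambda\in\cF^j$ \emph{popular for $z$} if
\[
\mathbb P\bigl(\lambda\in\cL_j(U,z)\mid K^-=(a,j-1-a,p_{j+1},\dots,p_L)\bigr)>L^4/|\cF|^j.
\]
In both definitions, a conditional probability given a null event is taken to be zero. Summing over $\lambda$ shows that at most a fraction $L^{-2}$ of $\cF^j$ is popular for $z$. Let $\cL^*_j(u,z)$ be $\cL_j(u,z)$ with the popular tuples removed.

Put $z_j=(J,A_{j+1},\dots,A_L)$. Say that \emph{test $j$ passes} if some $\lambda\in\cL_j^*(U,z_j)$ has $A_i\in\lambda_i$ for all $i\le j$. The outcomes of all tests are determined by $(U,Y_2)$.

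\emph{Step 2: tests $1,\dots,S$ usually pass.}
By \eqref{eq:d3} and Markov's inequality, $p(\Lambda|U,K)\ge1/L$ with probability at least $1-\epsilon$. In that case $(\Lambda_1,\dots,\Lambda_j)\in\cL_j(U,z_j)$ for every $j\le S$.

Consider the reference law of $(K,\Lambda,A_1,\dots,A_L)$ in which $K$ has its true law, $\Lambda$ is uniform given $K$, and the $A_j$ are generated by the channel. By \eqref{eq:d4}, the relative entropy of the true law with respect to it is at most $\sigma$. Under the reference law, given $K$ and for $j\le S$, the prefix $(\Lambda_1,\dots,\Lambda_j)$ is uniform and independent of $z_j$. The probability that some such prefix is popular for its $z_j$ is therefore at most $1/L$. By \eqref{eq:change}, its true probability is at most $\epsilon$. Thus tests $1,\dots,S$ all pass with probability at least $1-2\epsilon$.

\emph{Step 3: test $S+1$ also usually passes.}
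Let $\hat S+1$ be the index of the first failed test. By Fano's inequality and \eqref{eq:d2}, we have $\mathbb P(\hat S=S)\le\epsilon$. Hence test $S+1$ passes with probability at least $1-3\epsilon$.

The list $\cL=\cL^*_{S+1}(U,z_{S+1})$ is a function of $(U,K^-)$. Condition on $(U,X)$. A flat different from $\Lambda_i$ contains at most a fraction $1/q$ of the points of $\Lambda_i$. So a member of $\cL$ that does not begin with $\Lambda$ passes the test with probability at most $1/q$. It follows that the event
\[
\cE=\{(\Lambda,\mu)\in\cL\text{ for some flat }\mu\ni P_{S+1}\}
\]
has probability at least $1-3\epsilon-L^2/q$.

On $\cE$, choose the first such $\mu$ in a fixed order, and let $\gamma\in\Gamma^L$ be its vector of slopes. Off $\cE$, let every $\gamma_i$ be a symbol outside $\Gamma$. Then $\gamma$ is a function of $(U,X)$. Repeat Steps 1--3 for the second receiver to obtain $\cL',\cE',\mu',\gamma'$, where $\gamma'$ is a function of $(V,X)$. Since $U-X-V$, the vectors $\gamma$ and $\gamma'$ are conditionally independent given $X$.

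\emph{Step 4: the slopes rarely agree.}
Let $\mathbb Q=p(k^-)\,p(u|k^-)\,p(v|k^-)$, a law of $(K^-,U,V)$. By \eqref{eq:d1}, the true law has relative entropy at most $\sigma$ with respect to $\mathbb Q$. Under $\mathbb Q$ and given $K^-$, the lists $\cL$ and $\cL'$ are independent. Each has at most $L^2$ members. Because popular tuples were removed, each contains any specified tuple with probability at most $L^4/|\cF|^{S+1}$.

Fix $i\in[L]$. If $\gamma_i=\gamma'_i\in\Gamma$, then $\mu$ and $\mu'$ have the same $i$th line, since both flats contain $P_{S+1}$. In particular, some member of $\cL$ and some member of $\cL'$ have the same $i$th line in their last flats. Conditioning on $\cL'$ shows that this event has $\mathbb Q$-probability at most $L^2\cdot L^4/(|\Gamma|q)\le L^4/q$. By \eqref{eq:change},
\begin{equation}\label{eq:collision}
\mathbb P(\gamma_i=\gamma'_i\in\Gamma)=O(L^{-5}\log L).
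\end{equation}

\emph{Step 5: the input separates the slopes.}
For $g\in\Gamma$, put $\pi_g(x)=\mathbb P(\gamma_i=g|X=x)$ and $\pi'_g(x)=\mathbb P(\gamma'_i=g|X=x)$. Let $\Gamma_i(x)=\{g:\pi_g(x)\ge\pi'_g(x)\}$. By Cauchy--Schwarz, conditional independence and \eqref{eq:collision},
\begin{align*}
\mathbb P\bigl(\gamma_i\in\Gamma\setminus\Gamma_i(X)\bigr)+\mathbb P\bigl(\gamma'_i\in\Gamma_i(X)\bigr)
&=\E\sum_g\min\{\pi_g(X),\pi'_g(X)\}\\
&\le\Bigl(|\Gamma|\;\E\sum_g\pi_g(X)\pi'_g(X)\Bigr)^{1/2}
=O\bigl(L^{-3/2}\sqrt{\log L}\bigr).
\end{align*}
Sum over $i$. With probability at least $1-6\epsilon-o(1)$, both $\cE$ and $\cE'$ occur and
\begin{equation}\label{eq:box}
\gamma\in\prod_i\Gamma_i(X),\qquad\gamma'\in\prod_i\bigl(\Gamma\setminus\Gamma_i(X)\bigr).
\end{equation}

\emph{Step 6: counting.}
We finish with an elementary rectangle bound of the kind used for set disjointness \cite{bfs}. Given $K^-$, there are $|\cF|^{2S}q^{2L}$ possible inputs. For each of them, at most $(|\Gamma|^2/4)^L$ pairs $(\gamma,\gamma')$ satisfy \eqref{eq:box}. A point and a vector of slopes determine a flat. Hence the pairs $((\Lambda,\mu),(\Lambda',\mu'))$ that can arise in this way form a set $\cD(K^-)$ of size at most $4^{-L}|\cF|^{2(S+1)}$.

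On the event from Step 5, the product $\cL\times\cL'$ meets $\cD(K^-)$. By the properties of $\mathbb Q$ in Step 4, the $\mathbb Q$-probability that they meet is at most $L^84^{-L}\le1/L$. By \eqref{eq:change}, the true probability is at most $\epsilon$. Therefore $1-6\epsilon-o(1)\le\epsilon$. This gives $\epsilon\ge\frac17-o(1)$, and so $\sigma\ge\frac18\log L$ for large $L$.
\end{proof}

\section{Proof of Lemma \ref{lem:graph}}\label{app:graph}

\begin{proof}
Include each pair in $E$ independently with probability $1/N$. For $\cA'\subseteq\cA$ and $\cB'\subseteq\cB$, let $e(\cA',\cB')$ count the edges between them, and put $\ell=\log(4\nu)$. Since $\E\exp e(\cA',\cB')\le\exp(2|\cA'||\cB'|/N)$, the inequality
\begin{equation}\label{eq:edges}
e(\cA',\cB')\le2|\cA'||\cB'|/N+\ell\,(|\cA'|+|\cB'|)
\end{equation}
fails with probability at most $(4\nu)^{-|\cA'|-|\cB'|}$. The sum of these probabilities over nonempty sets is at most $(\sum_{i\ge1}4^{-i})^2=1/9$. By Chebyshev's inequality, $|E|<|\cA||\cB|/(2N)$ has probability at most $1/4$. So some $E$ has the required size and satisfies \eqref{eq:edges} for all $\cA',\cB'$.

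Let $\cA_s=\{a:Np(a)>s\}$ and $\cB_s=\{b:Nr(b)>s\}$. Let $x_0$ and $x_1$ be the integrals of $|\cA_s|$ over $[0,1]$ and $[1,\infty)$, and define $y_0,y_1$ from $|\cB_s|$ in the same way. Then $x_0+x_1=y_0+y_1=N$, and $|\cB_s|\le N$ for $s\ge1$. For $x,y\ge0$ we have
\[
\min\{x,y,xy\}=\min\{x,1\}\min\{y,1\}+(\min\{x,y\}-1)_+ .
\]
Apply this with $x=Np(a)$ and $y=Nr(b)$. Then $N$ times the sum in the lemma equals
\[
\int_0^1\!\!\int_0^1e(\cA_s,\cB_t)\,ds\,dt+\int_1^\infty e(\cA_s,\cB_s)\,ds.
\]
By \eqref{eq:edges}, this is at most $2x_0+\ell(x_0+y_0)+2x_1+\ell(x_1+y_1)=ND$.
\end{proof}

\section{Proof of Lemma \ref{lem:hash}}\label{app:hash}

\begin{proof}
Fix $(u,a^j)$ and put $m_S=p(a_S|u)\,q_1^{-(j-|S|)}$, so that $f_U=-\log\max_Sm_S$. A sequence that agrees with $a^j$ exactly on $S$ has the same $j$ hashes with probability $q_1^{-(j-|S|)}$. Thus the average over $\boldsymbol\xi$ of the probability $p(\hat y|\boldsymbol\xi,u)$ of the observed hashes is at most $\sum_Sm_S\le2^j\max_Sm_S$. Jensen's inequality gives the lower bound on the entropy.

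For the upper bound, consider the probability distribution
\[
r(\hat y|\boldsymbol\xi,u)=2^{-j}\sum_Sp(\hat y_S|\boldsymbol\xi,u)\,q_1^{-(j-|S|)}.
\]
It gives the hashes of $a^j$ probability at least $2^{-j}\max_Sm_S$. Entropy is at most cross-entropy, so $H(\hat Y|\boldsymbol\xi,U)\le\E f_U+j\log2$.
\end{proof}

\section{Proof of Lemma \ref{lem:pointwise}}\label{app:pointwise}

\begin{proof}
Let $\zeta$ be the maximum of zero and the following variables, for $S\subseteq[j]$ and $i\in[j]$:
\begin{gather}
\imath(A_S;B_S)-\imath(U;V)-\imath(A_S|U)-\imath(B_S|V),\label{eq:z1}\\
\imath(A_S|B_S)-\sum_{i\in S}\imath(A_i|B_i),\qquad
\imath(B_S|A_S)-\sum_{i\in S}\imath(B_i|A_i),\label{eq:z2}\\
\min\{\imath(A_i),\imath(B_i),\log N\}-\imath(A_i;B_i).\label{eq:z3}
\end{gather}
In the next two sums, $a,b$ denote values of $A_S,B_S$, and the sums run over the support. The exponential of \eqref{eq:z1} has mean
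\[
\sum p(a,b|u,v)\,p(a,b)\,p(u|a)\,p(v|b)\le1.
\]
The exponential of the first variable in \eqref{eq:z2} has mean $\sum p(b)\prod_{i\in S}p(a_i|b_i)\le1$, and the second is symmetric. The exponential of \eqref{eq:z3} has mean at most
\[
\sum_{(a_i,b_i)\in E}\min\{p(a_i),\,p(b_i),\,Np(a_i)p(b_i)\}\le D,
\]
by Lemma~\ref{lem:graph}. Hence $\E e^\zeta\le1+3\cdot2^j+jD\le2^j(4+D)$, and Jensen's inequality gives the bound on $\E\zeta$.

Now fix an outcome. Put $d_1=j\rho_1-f$ and $d_2=j\rho_2-f'$. These numbers are nonnegative, and for every $S$,
\begin{equation}\label{eq:def}
\imath(A_S)\ge|S|\rho_1-d_1,\qquad\imath(B_S)\ge|S|\rho_2-d_2.
\end{equation}
Let $S_0$ be the intersection of a set attaining $f_U$ and a set attaining $f'_V$. Put
\[
t=\imath(U;V)+\imath(A_{S_0}|U)+\imath(B_{S_0}|V).
\]
The variables $\imath(A_S|U)$ and $\imath(B_S|V)$ increase with $S$, and $\kappa\le\min\{\rho_1,\rho_2\}$. Therefore
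\[
f_U+f'_V+\imath(U;V)\ge t+(j-|S_0|)\kappa.
\]
It remains to prove
\begin{equation}\label{eq:goal}
\ba d_1+\alpha d_2+t+(j+2)\zeta\ge|S_0|\kappa.
\end{equation}
Since $\log N\ge j\kappa$, this is immediate when $t+2\zeta\ge\log N$. Assume that $t+2\zeta<\log N$.

By \eqref{eq:z1}, every $S\subseteq S_0$ has $\imath(A_S;B_S)\le t+\zeta$. For $i\in S_0$, the minimum in \eqref{eq:z3} is then at most $t+2\zeta<\log N$, so it equals $\imath(A_i)$ or $\imath(B_i)$. Consequently $\imath(A_i|B_i)\le\zeta$ or $\imath(B_i|A_i)\le\zeta$. Partition $S_0$ into a set $S_1$ on which the first inequality holds and a set $S_2$ on which the second holds. By \eqref{eq:def} and \eqref{eq:z2},
\[
|S_1|\rho_1-d_1\le\imath(A_{S_1})=\imath(A_{S_1};B_{S_1})+\imath(A_{S_1}|B_{S_1})\le t+(j+2)\zeta.
\]
Likewise $|S_2|\rho_2-d_2\le t+(j+2)\zeta$. Average these two inequalities with weights $\ba$ and $\alpha$. Since $\ba\rho_1=\alpha\rho_2=\kappa$, the result is \eqref{eq:goal}.
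\end{proof}

\end{document}
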